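# Edge universality for almost every size in matrix models with a continuous potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study ensembles of $n\times n$ Hermitian matrices with weight $\exp\{-N\operatorname{Tr}V\}$, assuming only that $V$ is continuous and confining. Let $a(t)$ be an edge of the limiting spectrum, regarded as a function of $t=n/N$. We prove that, for all but $o(N)$ sizes $n$, one of two things happens on the scale $N^{-2/3}$. If $a'(t)>0$, the edge statistics are those of the Gaussian Unitary Ensemble. If $a'(t)=0$, the extreme eigenvalue does not fluctuate on this scale. Nothing is assumed about the equilibrium measure. For convex potentials and for potentials of class $C^{3/2+\varepsilon}$, the second case occurs only for a null set of $t$.

## 1. Introduction

The local statistics of eigenvalues of a large random matrix are expected to depend only on the symmetry of the ensemble and on the type of the spectral point. For Hermitian matrix models this raises the question of how general the potential can be if the edge statistics are to remain those of the Gaussian ensemble.

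We consider $n\times n$ Hermitian matrices with the distribution
$$
Z_{n,N}^{-1}\exp\{-N\operatorname{Tr}V(\mathbf M)\}\,d\mathbf M. \tag{1.1}
$$
Our only standing assumption is that
$$
V:\mathbf R\to\mathbf R\ \text{ is continuous},\qquad t_*:=\liminf_{|\lambda|\to\infty}\frac{V(\lambda)}{2\log|\lambda|}>0. \tag{1.2}
$$
Let $N\to\infty$ and $n/N\to t\in(0,t_*)$. The counting measure of the eigenvalues, divided by $N$, converges in probability to the measure $\mu_t$ that minimizes
$$
\int V\,dm-\iint\log|\lambda-\lambda'|\,dm(\lambda)\,dm(\lambda')
$$
among positive measures of mass $t$; see [1]. The support $S_t$ of $\mu_t$ is compact and increases with $t$. It may have infinitely many components, and $\mu_t$ need not have a density.

For quadratic $V$ the rescaled eigenvalues near the right edge converge to the *Airy process* [10, 20]. This is the determinantal process with the kernel
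$$
\mathcal K(\xi,\xi')=\int_0^\infty \mathrm{Ai}(\xi+s)\,\mathrm{Ai}(\xi'+s)\,ds. \tag{1.3}
$$
Its largest point has the Tracy–Widom distribution $F_{TW}$.

The same limit holds for real analytic potentials with a regular equilibrium measure. This follows from the Riemann–Hilbert asymptotics of [3, 9]. Pastur and Shcherbina [17] gave another proof, in which the Airy equation arises from the slow linear drift of the recurrence coefficients with their index. McLaughlin and Miller [16] replaced analyticity by two Lipschitz derivatives. Levin and Lubinsky [13] reduced the Airy limit, under hypotheses on the equilibrium measure, to the asymptotics of the kernel on the diagonal. For smooth potentials and general $\beta$ see [2, 4, 11], and [5] for a recent approach through loop equations.

Regularity of the equilibrium measure can fail even for polynomial $V$, and other limits then appear [7]. Kuijlaars and McLaughlin [12] showed that it holds for generic $t$ if $V$ is analytic, and Colombo and Figalli [8] showed that it holds for almost every $t$ if $V\in C^{2,\alpha}$. Thus edge universality is known for typical $t$ when $V$ is smooth enough. In the bulk, much weaker hypotheses suffice if one asks only for convergence in measure [14, 15].

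In this paper we prove a statement of the latter kind at the edge, for every potential (1.2). The answer depends only on whether the edge moves when $t$ increases. In place of the expansion of the recurrence coefficients used in [17], we use the monotonicity of the edge in $n$ and Lebesgue's differentiation theorem. In particular, the local smoothness of $V$ that the Airy limit requires is derived rather than assumed.

The proof uses the Buyarov–Rakhmanov formula [6] and Totik's theorem on polynomial inverse images [19]. The use of normal families follows Lubinsky and Levin [13, 15]. Obtaining a differential equation from a Cauchy transform with a constant weight is a classical device of the theory of orthogonal polynomials.

## 2. Main Result

Fix $\lambda_*\in(-\infty,+\infty]$. Let $I$ be the interior of the interval of those $t\in(0,t_*)$ for which $\lambda_*\notin S_t$ and $S_t$ meets $(-\infty,\lambda_*)$. For $t\in I$ set
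$$
a(t)=\max\bigl(S_t\cap(-\infty,\lambda_*)\bigr).
$$
The choice $\lambda_*=\infty$ gives the right end of the spectrum, and finite $\lambda_*$ give the left ends of its gaps. The remaining edges are obtained by reflection. The function $a$ is nondecreasing, so up to a null set $I$ is the union of
$$
I_+=\{t:\ 0<a'(t)<\infty\},\qquad I_0=\{t:\ a'(t)=0\}.
$$

Take $n=\lceil tN\rceil$ in (1.1), and let $\Lambda_1>\Lambda_2>\dots$ be the eigenvalues lying to the left of $\lambda_*$. Define the centering $b_N(t)$, for large $N$, by
$$
\mathbf P\{\Lambda_1\le b_N(t)\}=F_{TW}(0).
$$
We say that distributions depending on $t$ converge *in measure* on a set if their Prokhorov distance from the limit tends to zero in Lebesgue measure on its compact subsets. Equivalently, every sequence of $N$ has a subsequence along which they converge for almost every $t$ in the set.

**Theorem 2.1.** *Let $V$ satisfy (1.2).*

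*(i) For almost every $t\in I_+$ there is $\gamma(t)\in(0,\infty)$ such that*
$$
\mu_t\bigl([a(t)-r,a(t)]\bigr)=\frac{2}{3\pi}\bigl(\gamma(t)\,r\bigr)^{3/2}(1+o(1)),\qquad r\downarrow0.
$$

*(ii) For every $l$, the joint distribution of*
$$
\gamma(t)N^{2/3}\bigl(\Lambda_j-b_N(t)\bigr),\qquad j=1,\dots,l,
$$
*converges in measure on $I_+$ to that of the $l$ largest points of the Airy process.*

*(iii) The distribution of $N^{2/3}(\Lambda_1-b_N(t))$ converges in measure on $I_0$ to the unit mass at zero.*

Thus, whatever the potential, $F_{TW}$ is the only nondegenerate type of law that occurs on the scale $N^{-2/3}$ for a positive proportion of sizes.

**Theorem 2.2.** *Suppose in addition that $V$ is locally a difference of convex functions, or that $V'$ is locally Hölder continuous of order greater than $1/2$. Then $I_0$ has measure zero.*

**Corollary 2.3.** *For the potentials of Theorem 2.2, in particular for every convex potential satisfying (1.2), the largest eigenvalue obeys*
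$$
\mathbf P\bigl\{\lambda_{\max}\le b_N(t)+s/(\gamma(t)N^{2/3})\bigr\}\to F_{TW}(s)
$$
*in measure on $(0,t_*)$.*

*Remarks.* 1) Both cases of Theorem 2.1 occur, and they can be interwoven. Let $a(s)$ be any continuous, nondecreasing, unbounded function equal to $\sqrt s$ near $0$. For
$$
V(\lambda)=2\int_0^\infty\operatorname{arccosh}\max\{1,|\lambda|/a(s)\}\,ds
$$
the Euler–Lagrange conditions show that $\mu_t$ is the integral over $s\in(0,t)$ of the arcsine laws of $[-a(s),a(s)]$. Hence $S_t=[-a(t),a(t)]$.

2) We do not assert convergence for every size, nor that $b_N(t)-a(t)=o(N^{-2/3})$. The finer fluctuations on $I_0$ are not identified. The method is specific to the unitary class.

## 3. Proof of the Main Result

All lemmas stated here, and Theorem 2.2, are proved in the next section.

*Preliminaries.* Let $u_t(z)=\int\log|z-\lambda|\,d\mu_t(\lambda)+\mathrm{const}$, normalized so that $u_t\le V/2$ on $\mathbf R$ with equality on $S_t$. This function is continuous [18]. Put $S_t^*=\{u_t=V/2\}$.

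Let $g_t$ be the Green function of $\mathbf C\setminus S_t$ with pole at infinity, extended subharmonically to $\mathbf C$. It is nonnegative, decreases in $t$, and vanishes almost everywhere on $S_t$. By [6],
$$
S_s\subset S_s^*\subset S_t,\qquad u_t-u_s=\int_s^tg_\sigma\,d\sigma\qquad(s<t). \tag{3.1}
$$
(Faster growth of $V$ may be assumed here, since raising $V$ outside a large interval does not affect these measures.)

The monotone map $t\mapsto S_t$ is continuous in the Hausdorff metric outside a countable set. At these *continuity points*, $S_t^*=S_t$ and $a$ is continuous. It suffices to work on $(t_0,t_1)$, where $t_0<t_1<t_2$ are continuity points in $I$. We always take $n\le t_2N$. The letters $C,c$ denote positive constants independent of $n$ and $N$, and
$$
h=N^{-2/3}.
$$

Let $f$ be a polynomial of degree at most $n$. Suppose that the integral of $f^2e^{-NV}$ over a fixed finite union of intervals containing $S_{t_2}$ is at most $1$. Nikolskii's inequality on short intervals and the weighted Bernstein–Walsh inequality [18] give
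$$
N^{-1}\log|f|\le u_{n/N}+o(1)\quad\text{uniformly on }\mathbf C. \tag{3.2}
$$
The one-point correlation function is the maximum of $f^2e^{-NV}$ over $f$ of degree less than $n$ and unit norm. Hence, with probability tending to one, all eigenvalues lie in any given neighborhood of $S_{t_2}$. Together with the convergence of the counting measure, (3.2) also shows that $\Lambda_1\to a(t)$ in probability if $n/N$ tends to a continuity point $t$.

*A change of variable.* If $\lambda_*=\infty$, replace it by a point to the right of $S_{t_2}$. Put $x=1/(\lambda_*-\lambda)$. The theorems are invariant under this substitution, and we keep the notation $\mu_t,S_t,u_t,g_t,\Lambda_j$ for the transplanted objects. Now $a(t)=\max S_t>0$, and $u_t$, $g_t$ have logarithmic poles at $0$.

Choose $L$ with $S_{t_2}\subset\{2/L<|x|<L/2\}$, and condition on all eigenvalues lying in $\Sigma=\{1/L\le|x|\le L\}$. This changes their law by $o(1)$ in total variation. Set
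$$
Q(x)=\tfrac12V(\lambda_*-1/x),\qquad w=e^{-2NQ}\mathbf 1_\Sigma,\qquad H_n=\operatorname{span}\{x^{-1},\dots,x^{-n}\}.
$$
The eigenvalues now form the determinantal process $\mathbf P_n$ given by the orthogonal projection onto $H_n$ in $L^2(w\,dx)$. Inequality (3.2) holds for $f\in H_n$ with $\|f\|\le1$.

Let $p_n$ be the $n$th orthogonal polynomial for the weight $x^{-2n}w$, with zeros $X_{n,1}>\dots>X_{n,n}$. The functions
$$
f_j(x)=\frac{x^{-n}p_n(x)}{x-X_{n,j}},\qquad j=1,\dots,n,
$$
form an orthogonal basis of $H_n$ that diagonalizes the form $\int xf^2w$. Therefore
$$
X_n:=X_{n,1}=\max_{f\in H_n}\frac{\int xf^2w}{\int f^2w} \tag{3.3}
$$
is nondecreasing in $n$.

**Lemma 3.1.** *Let $1/L\le b\le L$, $0<r\le L$, and $\Theta=\Theta(k,r)=c\,e^{ck\sqrt r}$ with a sufficiently small constant $c$.*

*(a) The probability $\mathbf P_n\{\Lambda_1\le b\}$ is nonincreasing in $n$, and*
$$
\mathbf P_{n+k}\{\Lambda_1\le b\}\cdot\mathbf P_n\{\Lambda_1>b+r\}\le1/\Theta.
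$$

*(b) If $b-2r\le X_n\le X_{n+k}\le b$ and $\Theta\ge2$, then $d\omega=\|f_1\|^{-2}f_1^2w\,dx$ satisfies*
$$
\int|x-b|\,d\omega\le10r,\qquad\omega\bigl((b+r,\infty)\bigr)\le6/\Theta.
$$

*(c) If $n/N$ tends to a continuity point $t\in(t_0,t_1)$, then $X_n\to a(t)$.*

We shall use the following observation twice. Let $Y_n$ be nondecreasing in $n$, with $Y_{\lceil tN\rceil}\to a(t)$ at continuity points, and let $k=o(N)$. The difference quotients of $Y$ converge weakly to the measure $da$. Hence, for every compact $E\subset(t_0,t_1)$ that carries no singular part of $da$,
$$
\limsup_{N\to\infty}\int_E\frac Nk\bigl(Y_{\lceil tN\rceil+k}-Y_{\lceil tN\rceil}\bigr)\,dt\le\int_Ea'(t)\,dt. \tag{3.4}
$$

*Proof of assertion (iii).* Let $q_n(\varepsilon)$ be the $\varepsilon$-quantile of $\Lambda_1$. Given $\varepsilon,\delta>0$, take $k=\lceil KN^{1/3}\rceil$ with $K$ so large that $\Theta(k,\delta h)\ge\varepsilon^{-2}$. Lemma 3.1(a) with $b=q_{n+k}(\varepsilon)$ gives
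$$
q_n(1-\varepsilon)-q_n(\varepsilon)\le q_{n+k}(\varepsilon)-q_n(\varepsilon)+\delta h.
$$
Apply (3.4) to $Y_n=q_n(\varepsilon)$ and compact sets $E\subset I_0$. It shows that $(q_{n+k}(\varepsilon)-q_n(\varepsilon))/h\to0$ in measure on $I_0$. Since $\varepsilon$ and $\delta$ are arbitrary, (iii) follows.

*A moving edge.* Let $R=a([t_0,t_2])$ be the set swept by the edge. By (3.1),
$$
R\cap(-\infty,a(t)]\subset S_t. \tag{3.5}
$$

**Lemma 3.2.** *For almost every $t\in I_+\cap(t_0,t_1)$, the point $x_0=a(t)$ is a density point of $R$, and*
$$
\kappa(t)=\lim_{y\downarrow0}g_t(x_0+y)/\sqrt y
$$
*is finite and positive. Put $\gamma(t)=(\kappa(t)/a'(t))^{2/3}$. There is an affine function $\ell_t$ of $\Re z$ such that, as $z\to0$ and $x\to x_0$,*
$$
(u_t-\ell_t)(x_0+z)=-\tfrac23\gamma(t)^{3/2}\,\Re z^{3/2}+o(|z|^{3/2}), \tag{3.6}
$$
$$
Q(x)\ge\ell_t(x)-o(|x-x_0|^{3/2}),\qquad Q(x)=\ell_t(x)+o(|x-x_0|^{3/2})\ \text{ for }x\in R. \tag{3.7}
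$$

The Riesz measure of $-\frac23\Re z^{3/2}$ has density $\sqrt{|x|}/\pi$ on the negative axis. So (3.6) proves assertion (i).

By the theorems of Lusin and Egorov, we can choose a compact set $E_1$ of continuity points, with measure arbitrarily close to that of $I_+\cap(t_0,t_1)$, having these properties:

- $E_1$ carries no singular part of $da$;
- $a'$ and $\kappa$ are continuous on $E_1$;
- the density limit and the remainders in (3.6), (3.7) are uniform on $E_1$.

The map $a$ is a homeomorphism of $E_1$ onto $G_1=a(E_1)$. Let $d(x)=\operatorname{dist}(x,G_1)$, and let $\alpha$ be the absolute constant in (4.2) below. By Fubini's theorem, the Marcinkiewicz integral $\int_0^1d(x_0-y)^\alpha y^{-1-\alpha}dy$ is finite for almost every $x_0\in G_1$. Moreover, $a'=0$ almost everywhere on the preimage of a null set. So there is a compact $E\subset E_1$, again of nearly full measure, such that $G=a(E)$ satisfies
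$$
\eta(\rho):=\sup_{x_0\in G}\int_0^\rho\frac{d(x_0-y)^\alpha}{y^{1+\alpha}}\,dy\to0,\qquad\sup_{x_0\in G}\frac{d(x_0+y)}{|y|}\to0 \tag{3.8}
$$
as $\rho,y\to0$. It suffices to prove (ii) on $E$.

The next lemma is the main estimate. Bound (3.2) has an error $o(N)$ in $\log|f|$. The lemma reduces this to $O(1)$ near the edge, using only the absence of zeros to the right.

**Lemma 3.3.** *There are $\rho_0,C>0$ with the following property. Let $t\in E$, $x_0=a(t)$, $h\le r\le\rho_0$ and $X_n\le x_0+r$. Let $f$ be the multiple of $f_1$ with $\|f\|^2=h$, and put $v=N^{-1}\log|f|-u_t$. Then*
$$
v(x_0+z)\le C(|z|+r)^{3/2},\qquad|z|\le\rho_0, \tag{3.9}
$$
$$
\int_0^\rho\frac{v^+(x_0+r-y)}{\sqrt y\,(s+y)^2}\,dy\le C\bigl(\eta(\rho)+(r/s)^\alpha\bigr),\qquad\rho\le\rho_0,\ \ s\ge Cr. \tag{3.10}
$$

Its first consequence is that the largest zero cannot linger near $G$.

**Lemma 3.4.** *For $x_0\in G$ and $r\ge h$, the number of $n\le t_2N$ with $|X_n-x_0|\le r$ is at most $CNr$.*

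From now on $k=\lceil N^{1/3}\rceil$, and $M$ is a constant so large that $\Theta(k,Mh)\ge2$. Denote the zeros of $\mathrm{Ai}$ by $\iota_1>\iota_2>\dots$.

**Lemma 3.5.** *Along a sequence of $N$, let $t_N\in E$, $t_N\to t$ and $n/N\to t$. Suppose that $X_n$ and $X_{n+k}$ lie within $Mh$ of $a_N=a(t_N)$. Then there are a subsequence, $\xi_0\in\mathbf R$ and $\tilde\gamma\in(0,\gamma(t)]$ such that*
$$
\tilde\gamma\bigl((X_{n,j}-a_N)/h-\xi_0\bigr)\to\iota_j\quad\text{for every }j,
$$
*and the variables $\tilde\gamma((\Lambda_j-a_N)/h-\xi_0)$ converge jointly in distribution to the ordered points of the Airy process.*

**Lemma 3.6.** *If $X_{n+2k}$ also lies within $Mh$ of $a_N$, then along this subsequence*
$$
\liminf\frac Nk(X_{n+k}-X_n)\ge\kappa(t)\,\tilde\gamma^{-3/2}.
$$

*Proof of assertion (ii).* For $s\in E$ write $n=\lceil sN\rceil$. By Lemma 3.1(c), $X_n\to a(s)$ uniformly on $E$. So for any $\delta>0$ we have $\operatorname{dist}(X_n,G)\le\delta$ for large $N$.

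If this distance exceeds $h$, then $X_n$ lies in a component $\Delta$ of $\mathbf R\setminus G$ of length at least $h$, within $\min(|\Delta|,\delta)$ of one of its ends. By Lemma 3.4, the corresponding $s$ have total measure at most $C\sum_\Delta\min(|\Delta|,\delta)$. This tends to zero with $\delta$. Also, by monotonicity,
$$
\int_E(X_{n+2k}-X_n)\,ds\le4Lk/N\le Ch.
$$
Hence the set
$$
E_N(M)=\{s\in E:\ \operatorname{dist}(X_n,G)\le h,\ \ X_{n+2k}-X_n\le(M-1)h\}
$$
satisfies $\limsup_N|E\setminus E_N(M)|\le C/M$.

Define
$$
\gamma_N(s)=\frac{(\iota_1-\iota_2)h}{X_{n,1}-X_{n,2}},\qquad D_N(s)=\frac Nk(X_{n+k}-X_n).
$$
Let $s_N\in E_N(M)$ and $s_N\to t$. Choose $t_N\in E$ with $|X_n-a(t_N)|\le h$. Then $t_N\to t$, so Lemmas 3.5 and 3.6 apply, and $\gamma_N(s_N)\to\tilde\gamma$ along the subsequence. The functions $\gamma$ and $\kappa$ are continuous on $E$, and $M$ is arbitrary. We conclude that
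$$
(\gamma_N-\gamma)^+\to0,\qquad(\kappa\gamma_N^{-3/2}-D_N)^+\to0 \tag{3.11}
$$
in measure on $E$.

Since $\kappa\gamma^{-3/2}=a'$, it follows that $(a'-D_N)^+\to0$ in measure, and so in $L^1(E)$. But (3.4) gives $\limsup\int_E(D_N-a')\le0$. Thus $D_N\to a'$ in $L^1(E)$, and (3.11) forces $\gamma_N\to\gamma$ in measure.

Lemma 3.5 now gives assertion (ii) with the centering $X_n-\iota_1h/\gamma(s)$. Since $F_{TW}$ is continuous and strictly increasing, this centering differs from $b_N(s)$ by $o(h)$ in measure. Theorem 2.1 is proved. $\square$

## 4. Auxiliary results

We use two facts of potential theory. First, let $v(z)=\mathrm{const}+\int\log|z-x|\,d\nu(x)$, where $\nu$ is a finite signed measure with compact support in $(-\infty,b]$. The functions $u_t$, $g_t$ and $\log|f_1|$ are of this form for suitable $b$. Poisson's formula in the variable $\sqrt z$ gives
$$
v(b+z)=\frac1\pi\int_0^\infty\Re\frac{\sqrt z}{z+y}\,\frac{v(b-y)}{\sqrt y}\,dy,\qquad z\notin(-\infty,0]. \tag{4.1}
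$$
Put $J(s)=\int_0^\infty v^+(b-y)\,y^{-1/2}(s+y)^{-2}dy$. For $s>0$, formula (4.1) has three consequences.

- **(P1)** If $v\ge0$, then $v(b+s)/\sqrt s$ is nonincreasing and $\sqrt s\,v(b+s)$ is nondecreasing.
- **(P2)** The derivative of $v(b+s)/\sqrt s$ equals $\chi(s)-J(s)/\pi$, where $\chi$ is nonnegative and nonincreasing.
- **(P3)** If $|\sin\theta|\ge\varepsilon$, then $v(b+se^{i\theta})\le v^+(b+s)+C(\varepsilon)s^{3/2}J(s)$.

The last one follows from the identity, for $z=se^{i\theta}$ with $|\theta|<\pi$,
$$
\Re\frac{\sqrt z}{z+y}=\frac{\sqrt s\cos(\theta/2)}{s+y}\left(1+\frac{2sy(1-\cos\theta)}{|z+y|^2}\right).
$$

Second, the two-constants theorem provides an absolute constant $\alpha\in(0,1)$ with the following property. Let $\psi$ be subharmonic in the disc $B(x,2y)$, where $x$ is real. If $m\ge0$ and $\psi\le m$ on a subset of $[x-y,x+y]$ of measure at least $y/2$, then
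$$
\sup_{B(x,y)}\psi^+\le2^{-\alpha}\sup_{B(x,2y)}\psi^++m. \tag{4.2}
$$

**Proof of Lemma 3.1.** Let $\mathsf T_j$ be the Chebyshev polynomials, and put
$$
T(x)=\mathsf T_{\lfloor k/2\rfloor}\Bigl(1+\frac{x-b}{L^2bx^2}\Bigr).
$$
Then $TH_n\subset H_{n+k}$. On $\Sigma$ we have $|T|\le1$ for $x\le b$, $T\ge1$ for $x\ge b$, and $T^2\ge\Theta$ for $x\ge b+r$.

(a) For a subspace of $H_{n+k}$, let $\mathcal L$ and $\mathcal R$ be the matrices of the forms $\int_{x\le b}f^2w$ and $\int_{x>b}f^2w$. For the whole space, $\det\mathcal L/\det(\mathcal L+\mathcal R)=\mathbf P_{n+k}\{\Lambda_1\le b\}$. By the min–max principle, this ratio can only increase on passing to a subspace. The subspace $H_n$ gives the monotonicity.

For the subspace $TH_n$, use $T$ times an orthonormal basis of $H_n$. Then $\mathcal L\le1$ and
$$
\operatorname{Tr}\mathcal R\ge\Theta\,\mathbf E_n\#\{j:\Lambda_j>b+r\}.
$$
The ratio equals $\det(1+\mathcal L^{-1}\mathcal R)^{-1}\le(1+\operatorname{Tr}\mathcal R)^{-1}$, which proves the inequality.

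(b) If $X_{n+k}\le b$ and $f\in H_n$, then (3.3) applied to $Tf$ gives
$$
\Theta\int_{x>b+r}(x-b)f^2w\le\int(b-x)^+f^2w. \tag{4.3}
$$
Put $P=\int_{x>b+r}(x-b)\,d\omega$. Since $\omega$ has mean $X_n$,
$$
\int(b-x)^+d\omega\le2r+\int(x-b)^+d\omega\le3r+P.
$$
With (4.3) this gives $P\le3r/(\Theta-1)$, and both bounds follow.

(c) By (3.2), $f^2w/\|f\|^2$ is exponentially small away from $S_t$, uniformly in $f\in H_n$. Hence $\limsup X_n\le a(t)$.

Suppose that $X_n\le b<a(t)$ along a subsequence, where $b\ge1/L$. Choose $r>0$ and a continuity point $s<t$ with $a(s)>b+r$. Apply (4.3) to an orthonormal basis of $H_{\lceil sN\rceil}$, with $k=n-\lceil sN\rceil\ge cN$. Then the expected number of eigenvalues beyond $b+r$ under $\mathbf P_{\lceil sN\rceil}$ tends to zero. This contradicts $\Lambda_1\to a(s)$. $\square$

**Proof of Lemma 3.2.** For almost every $t\in I_+$, the point $x_0=a(t)$ is a density point of $R$ and the monotone function $s\mapsto g_s(L)$ is differentiable at $t$. Fix such a $t$, and let $s$ be close to it. Property (P1), applied to $|g_s-g_t|$ with $b=\max(a(s),x_0)$, gives
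$$
|g_s-g_t|(b+y)\le C|s-t|/\sqrt y,\qquad0<y\le L/2. \tag{4.4}
$$

Let $s<t$ and $r=x_0-a(s)$, which is comparable to $t-s$. By (3.5), $g_t$ vanishes on a subset of $[x_0-r/2,x_0]$ of measure at least $r/4$. On this interval $g_s\ge\frac12g_s(x_0+r)$, by (P1). Therefore (4.1) and (4.4) yield
$$
c\,g_s(x_0+r)\le(g_s-g_t)(x_0+r)\le C\sqrt r.
$$
Since $g_t\le g_s$, property (P1) shows that $\kappa=\kappa(t)$ exists and is finite and positive.

Up to a constant, $g_s(z)+\log|z|$ is the potential of a positive measure on $(-\infty,a(s)]$. On a circle centered at $a(s)$, it is therefore largest at the rightmost point. Using (P1) once more, and $g_s\le g_t$ for $s>t$, we obtain
$$
g_s(x_0+z)\le C(|z|+|t-s|)^{1/2} \tag{4.5}
$$
for all small $z$ and $s-t$.

Write $a'=a'(t)$, fix $\sigma$, and consider $r^{-1/2}g_{t+r\sigma}(x_0+rz)$ as $r\to0$. These functions are nonnegative, subharmonic and locally bounded. They vanish on subsets of $(-\infty,a'\sigma]$ of asymptotically full measure. Iterating (4.2) shows that they are uniformly small near this ray.

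Hence every sequence has a locally uniformly convergent subsequence. The limit is nonnegative, harmonic off the ray and zero on it, so it is a multiple of $\Re\sqrt{z-a'\sigma}$. By (4.4), it differs from $\kappa\sqrt y$ by $O(y^{-1/2})$ as $z=y\to+\infty$. Thus
$$
r^{-1/2}g_{t+r\sigma}(x_0+rz)\to\kappa\,\Re\sqrt{z-a'\sigma}\quad\text{locally uniformly in }z. \tag{4.6}
$$

Fix a small $\delta>0$. For $t-\delta\le s<t$, the function $g_s$ is harmonic in $B(x_0,c(t-s))$. Let $\hat g_s$ be its first order Taylor polynomial at $x_0$, which by symmetry depends only on $\Re z$. By (4.5),
$$
|g_s-\hat g_s|(x_0+z)\le C\min\{|z|^2(t-s)^{-3/2},\ |z|(t-s)^{-1/2}\}.
$$
Define $\hat u_{t-\delta}$ in the same way, and set $\ell_t=\hat u_{t-\delta}+\int_{t-\delta}^t\hat g_s\,ds$. For $\theta\ge0$, formulas (3.1), (4.6) and dominated convergence show that $r^{-3/2}(u_{t+r\theta}-\ell_t)(x_0+rz)$ converges locally uniformly to
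$$
\frac\kappa{a'}\,\Re\left[\int_0^\infty\Bigl(\sqrt{z+y}-\sqrt y-\frac z{2\sqrt y}\Bigr)dy+\int_0^{a'\theta}\sqrt{z-y}\,dy\right]=-\frac{2\kappa}{3a'}\,\Re(z-a'\theta)^{3/2}.
$$
The case $\theta=0$ is (3.6). If $a'\theta>1$, the limit vanishes on $[-1,1]$. On $[x_0-r,x_0+r]$ we then have $Q\ge u_{t+r\theta}$, with equality on $R$ by (3.5). This gives (3.7). $\square$

**Proof of Lemma 3.3.** Translate so that $x_0=0$, and put $U=N^{-1}\log|f|$. For $x'=a(t')\in G_1$ write $\ell^{x'}=\ell_{t'}$. Choose $\rho_1<1/L$ such that, for all $x'\in G_1$ and at distances up to $\rho_1$ from $x'$:

- $u_{t'}-\ell^{x'}=O(|z-x'|^{3/2})$;
- $Q-\ell^{x'}=O(|x-x'|^{3/2})$ on $R$;
- $R$ fills at least $9/10$ of each interval centered at $x'$.

By (3.1) and (3.2), $v$ is bounded above on $\mathbf C$, apart from a logarithmic singularity at the pole $-x_0$ of the original coordinate.

The constants $\varepsilon$, $\rho\le\rho_1/12$ and $K\ge3$ will be chosen later, in this order. Until then, $C$ does not depend on them. Assume $Kr\le\rho$, and set
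$$
Z=Z(z)=|z|+Kr,\qquad\Gamma=\max\Bigl\{1,\ \sup_{|z|\le\rho_1}v(z)/Z(z)^{3/2}\Bigr\}<\infty.
$$
We must bound $\Gamma$.

*Step 1.* Let $|z|\le2\rho$, and let $x'\in G_1$ satisfy $|z-x'|+r\le Z$. Both $\ell^0$ and $\ell^{x'}$ are within $CZ^{3/2}$ of $Q$ on $R\cap[x'-Z,x'+Z]$. Hence $|\ell^0-\ell^{x'}|\le CZ^{3/2}$ on $B(0,4Z)$. Consequently
$$
\mathcal M(y):=\sup_{B(x',y)}(U-\ell^{x'})^+\le C\Gamma Z^{3/2}\qquad\text{for }y\le2Z.
$$
The set $\{f^2w>1\}$ has measure at most $h$. So for $h\le y\le Z$ we have $U\le Q\le\ell^{x'}+Cy^{3/2}$ on a subset of $[x'-y,x'+y]$ of measure at least $y/2$. By (4.2),
$$
\mathcal M(y)\le2^{-\alpha}\mathcal M(2y)+Cy^{3/2}.
$$
Iterating from $y=|z-x'|+r$, we get
$$
v(z)\le(\ell^{x'}-u_t)(z)+C\Gamma Z^{3/2-\alpha}(|z-x'|+r)^\alpha. \tag{4.7}
$$
The first term is always at most $CZ^{3/2}$. If $x'\le0$, then $u_t\ge u_{t'}$, so it is at most $C|z-x'|^{3/2}$ and is absorbed by the second term.

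*Step 2.* Take $z=r-y$ with $0<y\le\rho$, and let $x'$ be a point of $G_1$ nearest to $-y$. Then $x'\le0$. For $s\ge Kr$, (4.7) gives
$$
v^+(r-y)\le C\Gamma(s+y)^{3/2-\alpha}(d(-y)+r)^\alpha.
$$
Therefore, for every $\rho'\le\rho$,
$$
\int_0^{\rho'}\frac{v^+(r-y)}{\sqrt y\,(s+y)^2}\,dy\le C\Gamma\bigl(\eta(\rho')+(r/s)^\alpha\bigr). \tag{4.8}
$$
The integral over $y\ge\rho$ is at most $C(\rho)$. So, with $b=r$ in the definition of $J$,
$$
J(s)\le C\Gamma(\eta(\rho)+K^{-\alpha})+C(\rho),\qquad s\ge Kr. \tag{4.9}
$$

*Step 3.* Let $K\ge4/\varepsilon$. By (3.8), we may take $\rho$ so small that $d(x)\le\varepsilon|x|/4$ for $|x|\le2\rho$.

If $|z|\le2\rho$ and $|\Im z|\le\varepsilon Z/2$, then $\operatorname{dist}(z,G_1)+r\le\varepsilon Z$. In this case (4.7) gives
$$
v(z)\le(C+C\Gamma\varepsilon^\alpha)Z^{3/2}. \tag{4.10}
$$
If $|z|\le\rho$ and $|\Im z|>\varepsilon Z/2$, write $z=r+se^{i\theta}$. Then $\varepsilon Z/2\le s\le Z$ and $|\sin\theta|\ge\varepsilon/2$. Apply (P3). Estimate $v(r+s)$ by (4.10), and $J(s)\le C(\varepsilon)J(Z)$ by (4.9).

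Finally, for $\rho\le|z|\le\rho_1$ we have $v/Z^{3/2}\le C(\rho)$. Altogether,
$$
\Gamma\le C(\varepsilon,\rho)+\Gamma\bigl[C\varepsilon^\alpha+C(\varepsilon)(\eta(\rho)+K^{-\alpha})\bigr].
$$
Choose $\varepsilon$, then $\rho$ and $K$, so that the bracket is at most $1/2$. Then $\Gamma\le C$. With $\rho_0=\rho/K$ this gives (3.9), and (4.8) gives (3.10). $\square$

**Proof of Lemma 3.4.** We may assume $r\le\rho_0/200$. Let $n$ and $n+k$ be the smallest and the largest index being counted. Note that $Nr^{3/2}\ge1$. If $\Theta(k,r)<2$, then $k\le Cr^{-1/2}\le CNr$.

Otherwise apply Lemma 3.1(b) with $b=x_0+r$, and let $f$ be as in Lemma 3.3. Half of the mass of $\omega$ lies within $20r$ of $b$, so $f^2w\ge h/(80r)$ at some point there. Consider
$$
\psi(z)=r^{-3/2}\bigl(N^{-1}\log|f|-\ell_t\bigr)(x_0+rz),\qquad a(t)=x_0.
$$
By (3.7), $\psi\ge-C$ at a point of $B(0,21)$. By (3.6) and (3.9), $\psi\le C$ on $B(0,200)$. Being subharmonic, $\psi$ is bounded in $L^1(B(0,10))$. It is harmonic off $(-\infty,1]$, so $\psi\ge-C$ on $[2,5]$.

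The set $R\cap[x_0+2r,x_0+5r]$ has measure at least $2r$, and $Q\le\ell_t+Cr^{3/2}$ on it. Hence
$$
e^{-CNr^{3/2}}\le\omega\bigl((b+r,\infty)\bigr)\le6/\Theta(k,r),
$$
which gives $k\le CNr$. $\square$

**Proof of Lemma 3.5.** Take $f$ and $v$ as in Lemma 3.3, with $x_0=a_N$ and $r=Mh$. In the variable $\xi=(x-a_N)/h$, define
$$
F_N(\xi)=f(x)e^{-N\ell_{t_N}(x)},\qquad W_N(\xi)=w(x)e^{2N\ell_{t_N}(x)},\qquad A_N(\xi)=(\xi-\xi_1^N)F_N(\xi),
$$
where $\xi_j^N=(X_{n,j}-a_N)/h$.

*Step 1: compactness.* By (3.7), the $W_N$ are locally uniformly bounded and tend to $1$ in $L^1_{\rm loc}$. By (3.6) and (3.9), $F_N$ continues analytically to $|\zeta|\le\rho_0/h$, with $\log|F_N(\zeta)|\le C(1+|\zeta|)^{3/2}$. By Lemma 3.1(b),
$$
\int F_N^2W_N=1,\qquad\int|\xi|F_N^2W_N\le C. \tag{4.11}
$$
Along a subsequence, $\xi_1^N\to\xi_1$ and $F_N\to F$ locally uniformly. The limit $F$ is real entire of order at most $3/2$, and $\int F^2=1$. The zeros $\xi_j$ of $A=(\zeta-\xi_1)F$ are the finite limits of the $\xi_j^N$. They are real and at most $\xi_1$, and
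$$
\int\frac{A(\xi)^2}{1+|\xi|}\,d\xi<\infty. \tag{4.12}
$$
By (4.11), the inner products of the functions $A_N/(\xi-\xi_j^N)$ converge. Since the $f_j$ are orthogonal,
$$
\int\frac{A(\xi)^2\,d\xi}{(\xi-\xi_i)(\xi-\xi_j)}=0,\qquad i\ne j. \tag{4.13}
$$
In particular, the zeros of $A$ are simple.

*Step 2: the Airy equation.* For $\Im\zeta\ne0$ put
$$
m(\zeta)=\int A(\xi)^2\Bigl(\frac1{\xi-\zeta}-\frac1{\xi-\xi_1}\Bigr)d\xi.
$$
Since $A$ is entire, the restrictions of $m$ to the two half-planes extend to entire functions $m_\pm$, and $m_+-m_-=2\pi iA^2$. By (4.13), $m_+(\xi_j)=0$ for all $j$, and $m_+'(\xi_1)=\int F^2=1$. Thus $\tilde A=m_+/A$ is entire. So is
$$
\Omega=A\tilde A'-A'\tilde A=A^2(m_\pm/A^2)'.
$$
Off the real axis, $\Omega=m'-2mA'/A$. Also $\Omega(\xi_1)=-1$.

Hadamard's factorization gives
$$
\frac{A'}A=\mathrm{const}+\sum_j\Bigl(\frac1{\zeta-\xi_j}+\frac{\xi_j}{1+\xi_j^2}\Bigr).
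$$
Hence $A'/A$, $m$ and their derivatives are all $O((1+|\zeta|)^p|\Im\zeta|^{-2})$ for some $p$. An entire function with a bound $O((1+|\zeta|)^p|\Im\zeta|^{-q})$ is a polynomial. To see this, multiply it by $(\zeta^2-\beta^2)^q$ and use the maximum principle on $|\zeta|\le\beta$.

On the imaginary axis, as $|\zeta|\to\infty$, we have $m=O(1)$ and $m'=o(1)$ by (4.12), while $A'/A=o(|\zeta|)$ and $(A'/A)'=o(1)$. So the polynomial $\Omega$ is constant, and $\Omega\equiv-1$.

It follows that $A\tilde A''=A''\tilde A$ and that $A$, $\tilde A$ have no common zeros. Thus $A''/A=(A'/A)'+(A'/A)^2$ is entire. By the same bounds it is a polynomial of degree at most one:
$$
A''=(c_1\zeta+c_0)A,\qquad c_0,c_1\in\mathbf R.
$$
If $c_1=0$, no nonzero solution satisfies (4.12). If $c_1<0$, the zeros are unbounded above. So $c_1=\tilde\gamma^3$ with $\tilde\gamma>0$, and (4.12) leaves only
$$
A(\zeta)=\mathrm{const}\cdot\mathrm{Ai}\bigl(\tilde\gamma(\zeta-\xi_0)\bigr).
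$$
This proves the assertion about the zeros.

*Step 3: the bound $\tilde\gamma\le\gamma(t)$ and the right tail.* Put
$$
\Phi_N(s)=\frac{Nv(a_N+(M+s)h)}{\sqrt s},\qquad\vartheta=\tfrac23\bigl(\gamma(t)^{3/2}-\tilde\gamma^{3/2}\bigr).
$$
By (3.6) and Step 2, $\Phi_N$ converges pointwise to a function equal to $\vartheta s+o(s)$ as $s\to\infty$. Apply (P2) with $b=a_N+Mh$. Since $Nh^{3/2}=1$, it gives $\Phi_N'(s)=\chi_N(s)-J(sh)/\pi$, with $\chi_N$ nonnegative and nonincreasing.

Fix $\varepsilon>0$. We claim that $J(sh)\le\varepsilon$ for $s\ge s_\varepsilon$ and large $N$. The part $y\le\rho$ of the integral is controlled by (3.10), with $\rho$ small. The part $y\ge\rho$ tends to zero by (3.1) and (3.2), because $n/N-t_N\to0$.

Thus $\Phi_N'\ge-\varepsilon$ for $s\ge s_\varepsilon$. As $\varepsilon$ is arbitrary, $\vartheta\ge0$, that is, $\tilde\gamma\le\gamma(t)$.

Next take a large fixed $s_1\ge s_\varepsilon$. For large $N$, the mean value theorem gives a point of $[s_1,2s_1]$ at which $\Phi_N'\le\vartheta+\varepsilon$. Hence $\Phi_N'\le\vartheta+2\varepsilon$ for all $s\ge2s_1$. Together with (3.9), this yields
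$$
Nv(a_N+h\xi)\le(\vartheta+3\varepsilon)\xi^{3/2}+C,\qquad\xi\ge0.
$$
By (3.6) and (3.7), $N(Q-u_{t_N})\ge(\frac23\gamma(t)^{3/2}-\varepsilon)\xi^{3/2}$ as long as $h\xi$ is below a small constant. Beyond that, $f^2w\le e^{-cN}$ by (3.2). Taking $\varepsilon$ small, we obtain
$$
F_N(\xi)^2W_N(\xi)\le Ce^{-c\xi^{3/2}},\qquad\xi\ge0. \tag{4.14}
$$

*Step 4: the kernel.* With respect to $W_N\,d\xi$, the rescaled eigenvalues have the kernel
$$
\mathcal K_N(\xi,\xi')=\sum_{j=1}^n\frac{A_N(\xi)A_N(\xi')}{\nu_j^N(\xi-\xi_j^N)(\xi'-\xi_j^N)},\qquad\nu_j^N=\int\frac{A_N^2W_N}{(\xi-\xi_j^N)^2}\,d\xi.
$$
Each term converges, by Step 1. Bessel's inequality for the function $A_N\mathbf 1_{[-\beta,\beta]}$ gives
$$
\sum_{\xi_j^N<-2\beta}\frac1{\nu_j^N(\xi_j^N)^2}\le4\Bigl(\int_{-\beta}^\beta A_N^2W_N\Bigr)^{-1}.
$$
Since $\mathrm{Ai}\notin L^2(\mathbf R)$, the right side tends to zero as $N\to\infty$ and then $\beta\to\infty$. So we may pass to the limit term by term.

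Parseval's identity in (1.3), for the Dirichlet eigenfunctions $\mathrm{Ai}(\iota_j+\cdot)$ on the half-line, shows that
$$
\mathcal K(\xi,\xi')=\sum_j\frac{\mathrm{Ai}(\xi)\mathrm{Ai}(\xi')}{(\xi-\iota_j)(\xi'-\iota_j)}.
$$
The functions $\mathrm{Ai}(\xi)/(\xi-\iota_j)=\mathcal K(\xi,\iota_j)/\mathrm{Ai}'(\iota_j)$ have unit norm, because $\mathcal K$ is a projection. Therefore, locally uniformly,
$$
\mathcal K_N(\xi,\xi')\to\tilde\gamma\,\mathcal K\bigl(\tilde\gamma(\xi-\xi_0),\tilde\gamma(\xi'-\xi_0)\bigr). \tag{4.15}
$$

The ratio $\mathcal K_N(\xi,\xi)/A_N(\xi)^2$ decreases for $\xi>M$. So (4.14) bounds $\mathcal K_N(\xi,\xi)W_N(\xi)$ by $Ce^{-c\xi}$ for $\xi\ge M+1$. By Hadamard's inequality, the Fredholm expansions of the generating functionals on any half-line $(-\beta,\infty)$ converge. This gives the joint convergence of the largest eigenvalues. $\square$

**Proof of Lemma 3.6.** Passing to a further subsequence, apply Lemma 3.5 also to $n+k$. Denote the resulting kernel by $\mathcal K_N'$ and its parameters by $\tilde\gamma',\xi_0'$. Recall that
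$$
\mathcal K(\xi,\xi)\sim\sqrt{|\xi|}/\pi\ \ (\xi\to-\infty),\qquad\log\mathcal K(\xi,\xi)=-\tfrac43\xi^{3/2}+O(\log\xi)\ \ (\xi\to+\infty). \tag{4.16}
$$
Since $H_n\subset H_{n+k}$, we have $\mathcal K_N\le\mathcal K_N'$ on the diagonal. The two asymptotics in (4.16) then force $\tilde\gamma'=\tilde\gamma$. Hence $\frac Nk(X_{n+k}-X_n)\to\xi_0'-\xi_0$.

Write $a=a(t)$ and $S^\delta=\{x\le a:\operatorname{dist}(x,S_t)\le\delta\}$. By [19, Theorem 2.1], any finite union of intervals can be turned, by an arbitrarily small change of its endpoints, into the full preimage of $[-1,1]$ under a real polynomial. Apply this to $S^{2\delta}$ in the variable $1/x$, and translate in that variable to restore the endpoint $1/a$. We obtain a polynomial $P$ with $P(1/a)=1$ and
$$
S^\delta\subset\tilde S:=\{z:P(1/z)\in[-1,1]\}\subset S^{3\delta}.
$$
The Green function of $\tilde S$ with pole at $0$ is $\tilde g(x)=\operatorname{arccosh}|P(1/x)|/\deg P$ for real $x\notin\tilde S$. It tends to $g_t$ off $S_t$ as $\delta\to0$. By (P1), for each fixed $y>0$,
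$$
\tilde\kappa:=\lim_{y'\downarrow0}\frac{\tilde g(a+y')}{\sqrt{y'}}\ge\frac{\tilde g(a+y)}{\sqrt y}.
$$
Hence $\liminf_{\delta\to0}\tilde\kappa\ge\kappa(t)$.

Fix $\delta$ and put
$$
T_N(x)=\mathsf T_{\lfloor k/\deg P\rfloor}\bigl(P(1/x-1/a_N+1/a)\bigr),
$$
so that $fT_N\in H_{n+k}$. We estimate its norm on three parts of $\Sigma$.

- If $x\le a_N$ and $\operatorname{dist}(x,S_t)\le\delta/2$, then $|T_N|\le1$.
- If $x=a_N+h\xi$ with $\xi\ge0$, then $|T_N|\le e^{C\sqrt\xi}$, and (4.14) applies.
- Elsewhere $|T_N|\le e^{Ck}$, and $f^2w\le e^{-cN}$ by (3.2).

So $\|fT_N\|^2\le Ch$. The extremal property of the reproducing kernel gives $F_N^2T_N^2\le C\mathcal K_N'$ on the diagonal. Since $T_N(a_N+h\xi)\to\cosh(\tilde\kappa\sqrt\xi)$, we get
$$
F(\xi)^2\cosh^2(\tilde\kappa\sqrt\xi)\le C\,\mathcal K\bigl(\tilde\gamma(\xi-\xi_0'),\tilde\gamma(\xi-\xi_0')\bigr),\qquad\xi>0.
$$
Take logarithms and let $\xi\to\infty$. The terms of order $\xi^{3/2}$ cancel, and those of order $\sqrt\xi$ give $\tilde\kappa\le\tilde\gamma^{3/2}(\xi_0'-\xi_0)$. It remains to let $\delta\to0$. $\square$

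**Proof of Theorem 2.2.** Both hypotheses are preserved by our change of variable and by multiplication by a smooth cutoff. Abel's inversion formula therefore gives $\varphi\in L^1(0,L)$ with
$$
Q(x)=\int_0^x\sqrt{x-y}\,\varphi(y)\,dy,\qquad1/L\le x\le L.
$$
Indeed, $\varphi$ is a constant times the derivative of order $1/2$ of the cut-off $Q'$. It is integrable if $Q'$ has bounded variation, and bounded if $Q'$ is Hölder of order greater than $1/2$.

For $t\in(t_0,t_1)$ put
$$
b=a(t),\qquad H(z)=\int_0^b\Re\sqrt{z-y}\;\varphi(y)\,dy,\qquad v=u_t-H.
$$
Formula (4.1) holds for $v$ up to a multiple of $\Re\sqrt z$, so (P2) remains valid. On $[1/L,b]$ we have $v=u_t-Q\le0$. Hence $J\le C$, and the derivative of $v(b+s)/\sqrt s$ is at least $-C$.

Moreover, $v(b)=0$, $u_t(b+s)\ge u_t(b)-Cs$, and $H(b+s)-H(b)=o(\sqrt s)$. So $\liminf_{s\downarrow0}v(b+s)/\sqrt s\ge0$, and therefore $v(b+s)\ge-Cs^{3/2}$. It follows that, for $s\le1/L$,
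$$
(Q-u_t)(b+s)\le\sqrt s\int_b^{b+s}(|\varphi|+C).
$$
On the other hand, (P1) gives $g_\sigma(a(\sigma)+y)\ge c\sqrt y$ for $y\le L/2$. By (3.1),
$$
(Q-u_t)(b+s)\ge c\sqrt s\;\bigl|\{\sigma\in(t,t_1):a(\sigma)\le b+s/2\}\bigr|.
$$

Let $\tau$ be the image under $a$ of Lebesgue measure on $(t_0,t_1)$. The last two inequalities give $\tau(\Delta)\le C\int_{5\Delta}(|\varphi|+1)$ for every short interval $\Delta$, where $5\Delta$ is the concentric interval five times as long. Averaging over translates of $\Delta$ and letting its length tend to zero, we get $d\tau\le C(|\varphi|+1)\,dx$.

The image under $a$ of the set where $a'=0$ has Lebesgue measure zero. Hence $|I_0\cap(t_0,t_1)|\le\tau(a(I_0))=0$. $\square$
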